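\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Absence of Finite-dimensional Chaos in Localized Schr\"odinger Dynamics: Uniqueness for Time-dependent Potentials and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves that the spatially localized solutions of a nonlinear Schr\"odinger equation in $\R^3$ carry no finite-dimensional chaos: every compact invariant set of finite Hausdorff dimension has zero topological entropy. The equation may be a system and may depend periodically on time. No smallness, symmetry, genericity or spectral condition is imposed. The proof is based on a uniqueness theorem for arbitrary short-range time-dependent potentials in any dimension: a nonzero solution which is exponentially small as $t\to-\infty$ must radiate at arbitrarily high speeds. In particular, two localized solutions of the nonlinear equation which approach each other exponentially are equal.
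\end{abstract}

\section{Introduction}

Let $H_0=-\Delta_x$. We study the solutions of
\begin{equation}\label{NLS}
i\partial_t\psi=H_0\psi+\N(x,t,\psi),\qquad \psi:\R^3\times\R\to\mathbb C^d,
\end{equation}
that send nothing to spatial infinity. A solution $\psi\in C(\R;L^2)$ is called \emph{localized} if
\begin{equation}\label{loc}
\sup_{t\in\R}\|\psi(t)\|_{H^1\cap L^\infty}<\infty,\qquad
\lim_{R\to\infty}\sup_{t\in\R}\|\psi(t)\|_{L^2(|x|>R)}=0 .
\end{equation}
For such a solution $e^{itH_0}\psi(t)$ tends weakly to zero, so the free channel wave operators give no information about it. Standing waves are localized. The question is what other dynamics a family of localized solutions can have. We show that this dynamics has zero entropy whenever the family is finite-dimensional.

Throughout, $\N$ is continuous and $1$-periodic in $t$ (for instance, independent of $t$), and $\N(x,t,0)=0$. We assume that the real derivatives below exist, are continuous, and satisfy, for every $A$ and all $|z|\le A$,
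\begin{equation}\label{N}
|D_z\N|\le C_A(\jx^{-3}+|z|^2),\quad |\nabla_x\N|\le C_A(\jx^{-3}+|z|^2)|z|,\quad |D_z^2\N|\le C_A .
\end{equation}
Here $\jx=(1+|x|^2)^{1/2}$. Neither gauge invariance nor a conservation law is needed.

\subsection{Background and previous methods}

Soffer and Wu \cite{SW} proved high-frequency $L^p$ bounds for the wave operators of time-dependent potentials. Treating the nonlinearity as such a potential, they constructed free channel wave operators for NLS in the presence of solitons. This belongs to a program, surveyed in \cite{S24}, which splits a large solution into a free wave and a weakly localized remainder; see \cite{HJW} for recent progress in $\R^3$. According to the soliton resolution conjecture \cite{S06}, the remainder consists of solitons, at least generically.

Tao obtained a weak attractor for the radial cubic equation in $\R^3$ \cite{T04}. For intercritical equations in dimensions five and higher he proved that the remainder of every bounded radial solution approaches a compact invariant set \cite{T07}. These results lead to the problem of describing the flow on a compact invariant set. The remarks in \cite[Section 1]{T07} raise, among other possibilities, orbits connecting unstable solitons and distinct solutions that are asymptotic to each other.

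The earlier rigidity results known to us use special structure. Sigal \cite{Si} showed that a Fermi golden rule condition destroys periodic and quasi-periodic solutions under small nonlinear perturbations. Komech and Komech \cite{KK} classified the non-radiating solutions of a Klein--Gordon field with a point nonlinearity. Nakanishi and Schlag \cite{NS} excluded homoclinic orbits near the ground state energy by variational and virial arguments, and Nakanishi \cite{Na} treated the first excited state at small mass. Compactness alone does not prevent chaos. Finite-dimensional reductions of NLS with a potential are chaotic in numerical simulations \cite{Go}, and perturbed NLS equations on the circle have horseshoes \cite{Li}.

\subsection{Uniqueness for time-dependent potentials}

The difference of two solutions of \eqref{NLS} solves a linear equation with a time-dependent potential, which need not be self-adjoint or even complex linear. Our main tool applies to all such equations. It requires no regularity of the potential.

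\begin{theorem}\label{lin}
Let $n\ge1$, and let $w\in C(\R;L^2(\R^n))\cap L^\infty(\R;H^1(\R^n))$ take values in $\mathbb C^d$. Assume that, for some $\eps,\gamma,v,C>0$,
\begin{gather}
|(i\partial_t-H_0)w|\le C\jx^{-1-\eps}|w|\quad\text{a.e.},\label{short}\\
\|w(t)\|_{L^2}\le Ce^{\gamma t}\quad\text{for }t\le0,\label{past}\\
\liminf_{t\to+\infty}\|w(t)\|_{L^2(|x|>vt)}=0 .\label{future}
\end{gather}
Then $w\equiv0$.
\end{theorem}

The statement is false for $\eps=0$; see Example \ref{sharp}. The unique continuation theorems of \cite{KPV,EKPV} assume rapid decay in $x$ at two times. Here no rate of decay in $x$ is assumed, and it has to be produced from the decay in $t$.

We prove in turn that $w$ decays exponentially in $x$, that it decays faster than any exponential, and that it vanishes. This is the scheme of Froese and Herbst \cite{FH} for eigenfunctions. Their argument uses the fixed energy, which has no counterpart here. We use instead a weight whose front $|x|=X(t)$ decelerates. The deceleration gives a positive term, large enough to let the weight increase by a factor $e^{cT}$ behind the front and still be bounded at infinity. The construction combines time-dependent convex weights, as in $N$-body propagation estimates \cite{Gr,De}, with logarithmic convexity, as in \cite{EKPV}. The second step uses H\"ormander's convexification of Carleman weights \cite{Ho}.

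\subsection{Main results and applications to NLS equations}

\begin{theorem}\label{pairs}
Assume \eqref{N}, and let $\psi,\tilde\psi$ be localized solutions of \eqref{NLS}. If $\|\psi(t)-\tilde\psi(t)\|_{L^2}=O(e^{-\gamma|t|})$ for some $\gamma>0$, either as $t\to-\infty$ or as $t\to+\infty$, then $\psi\equiv\tilde\psi$.
\end{theorem}

Thus the exponentially stable and unstable manifolds of a localized solution contain no other localized solution. The reference solution is arbitrary; it need not be stationary or periodic. On the circle the statement fails, since the focusing cubic equation has orbits homoclinic to plane waves.

By a \emph{compact invariant set} we mean a compact set $\K\subset L^2(\R^3)$ with the following property. There is $A$ such that every $u\in\K$ is the initial value of a global solution with $\psi(k)\in\K$ for all $k\in\mathbb Z$ and $\sup_t\|\psi(t)\|_{H^1\cap L^\infty}\le A$. The map $\U:\psi(0)\mapsto\psi(1)$ is then a homeomorphism of $\K$. We write $h_\mu(\U)$ for its entropy with respect to an invariant probability measure $\mu$. Hausdorff dimension refers to the $L^2$ metric. The main result of the paper is the following.

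\begin{theorem}\label{main}
Assume \eqref{N}, and let $\K$ be a compact invariant set.
\begin{enumerate}
\item If $\mu$ is an ergodic invariant probability measure on $\K$ and some Borel set of finite Hausdorff dimension has positive measure, then $h_\mu(\U)=0$.
\item If $\K$ has finite Hausdorff dimension, or is a countable union of Borel sets of finite Hausdorff dimension, then $\U$ has zero topological entropy on $\K$.
\end{enumerate}
\end{theorem}

Typical examples are
\[
\N=V(x,t)\psi\pm|\psi|^2\psi,\qquad \N=-|\psi|^2\psi+|\psi|^3\psi,\qquad \N=-|\psi|^2\psi+|\psi|^4\psi ,
\]
saturated nonlinearities, and coupled cubic systems. Here $V$ is $C^1$ and $1$-periodic in $t$, with $|V|+|\nabla_xV|\lesssim\jx^{-3}$, and may be large. For none of these equations can a compact invariant set contain a horseshoe, by which we mean a H\"older embedded copy of a full shift for an iterate of $\U$. Nor can it contain a finite-dimensional invariant manifold with a compact subsystem of positive entropy. For the cubic equation the $L^\infty$ bound is automatic (Remark \ref{cubic}), so every compact subset of $H^1$ that is invariant under the flow is covered.

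\begin{remark}
Theorem \ref{main} is guided by the principle of Ledrappier and Young \cite{LY} that entropy is carried by unstable manifolds. Infinite-dimensional versions such as \cite{BY} assume that the linearized flow is contracting modulo compact operators. Ours is unitary modulo compact operators, so we give a direct argument. It uses Pesin's norms \cite{Pe} and a coding by return times in the manner of Ma\~n\'e \cite{Ma}.
\end{remark}

\begin{remark}
We do not prove that localized solutions are solitons. We also do not remove the dimension hypothesis from Theorem \ref{main}. Positive entropy always produces asymptotic pairs \cite{BHR}, but on an infinite-dimensional set they might converge too slowly for Theorem \ref{pairs} to apply. Sets which are compact only modulo translations are not treated.
\end{remark}

Section \ref{s2} contains the virial lemma. Theorems \ref{lin}, \ref{pairs} and \ref{main} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5}, respectively.

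\section{The virial lemma}\label{s2}

\subsection{Notation}

We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ for $X\lesssim Y\lesssim X$. Constants $C,c>0$ may change from line to line. Polar coordinates are $x=r\omega$. When $n=1$, integration in $\omega$ is the sum over $\omega=\pm1$. Products of vectors in $\mathbb C^d$ are summed over the components, and $a_+=\max(a,0)$.

\subsection{The virial identity and its radial form}

Let $w\in C([t_0,t_1];L^2)\cap L^\infty_tH^1_x$, with $F=(i\partial_t-H_0)w\in L^\infty_tL^2_x$. Let $b(x,t)$ be real. Assume that $b_t$, $b_{tt}$, $\nabla b_t$ and the $x$-derivatives of $b$ of orders one to four are bounded. Set
\[
m(t)=\int b_t|w|^2+2\nabla b\cdot\Im(\bar w\nabla w)\,dx,\qquad B=b_t-i(2\nabla b\cdot\nabla+\Delta b).
\]
The usual virial identity, justified by mollifying $w$ in $x$, reads
\begin{equation}\label{vir}
m\big|_{t_0}^{t_1}=\iint (b_{tt}-\Delta^2b)|w|^2+4\nabla b_t\cdot\Im(\bar w\nabla w)+4D^2b(\nabla w,\nabla\bar w)-2\Im(\bar F\,Bw)\,dx\,dt .
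\end{equation}

\begin{lemma}[Virial lemma]\label{VL}
Suppose in addition that $b=b(r,t)$ and
\[
b_r\ge0,\qquad b_{rr}=h^2,\qquad b_{tr}=2\vartheta h^2,
\]
where $h\ge 0$, $\vartheta$ is real, and $h,h_r,h_{rr},\vartheta h$ are bounded. Assume that $b$ vanishes near $x=0$. Alternatively, assume that $w$ has compact support in $\{x\neq0\}$; then the conditions on $b$ are needed only near this support. Put $W=r^{(n-1)/2}w$, $\tilde F=r^{(n-1)/2}F$, and
\begin{gather*}
\D W=(\partial_r+i\vartheta)(hW),\qquad \tilde BW=b_tW-i(2b_rW_r+h^2W),\\
\Gamma=b_{tt}-4\vartheta^2h^2+2(hh_{rr}-h_r^2)-r^{-3}b_r .
\end{gather*}
Then
\begin{equation}\label{VLeq}
m\big|_{t_0}^{t_1}\ge\iiint 4|\D W|^2+\Gamma|W|^2-2|\tilde F||\tilde BW|\,dr\,d\omega\,dt .
\end{equation}
Where $h>0$ we have $2(hh_{rr}-h_r^2)=h^2(\log h^2)_{rr}$ and
\begin{equation}\label{B}
|\tilde BW|\le\frac{2b_r}{h}|\D W|+\zeta|W|,\qquad \zeta=|b_t-2\vartheta b_r|+\frac{2b_r|h_r|}{h}+h^2 .
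\end{equation}
\end{lemma}

\begin{proof}
We have $r^{(n-1)/2}Bw=\tilde BW$. After an integration by parts in $r$, the terms of \eqref{vir} that do not contain $F$ become the integral in $dr\,d\omega\,dt$ of
\[
(b_{tt}-b_{rrrr})|W|^2+4b_{tr}\Im(\bar WW_r)+4b_{rr}|W_r|^2+\frac{b_r}{r^3}\Big(4|\nabla_\omega W|^2+(n-1)(n-3)|W|^2\Big).
\]
The last group is at least $-r^{-3}b_r|W|^2$. Moreover,
\[
\int4|\D W|^2dr=\int 4h^2|W_r|^2+8\vartheta h^2\Im(\bar WW_r)+(4\vartheta^2h^2-4hh_{rr})|W|^2\,dr .
\]
Since $b_{rrrr}=2hh_{rr}+2h_r^2$, this gives \eqref{VLeq}. For \eqref{B}, substitute $W_r=h^{-1}\D W-(h_r/h+i\vartheta)W$ in $\tilde BW$.
\end{proof}

\section{Time-dependent potentials in $\R^n$}\label{s3}

In this section $w$ satisfies the hypotheses of Theorem \ref{lin}. We may assume $\eps\le1/2$ and $v\ge1$. Put
\[
\nu=\gamma/8,\qquad \mathbf e=|w|^2+|\partial_rw|^2,\qquad
\E_\kappa(\Omega)=\iint_\Omega e^{2(\kappa r-\nu t)}\,\mathbf e\,dx\,dt .
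\]
Sets $\Omega$ are described in the variables $(t,r)$, and $\E_\kappa$ denotes the integral over all of space-time.

\subsection{An a priori bound}

\begin{lemma}\label{margin}
For $\kappa>0$ and $L\ge0$,
\[
\E_\kappa\big(\{\kappa r\le\tfrac34\nu|t|,\ |t|\ge L\}\big)\le C_\kappa e^{-\nu L/2}.
\]
\end{lemma}

\begin{proof}
For $t>0$ the weight is at most $e^{-\nu t/2}$ on this set, and $w$ is bounded in $H^1$. For $t<0$, use \eqref{vir} with the radial function $b$ given by $b_r=\arctan r$. Then $D^2b\ge\jx^{-2}I$, and so
\[
\int_{t-1}^t\int\jx^{-2}\,\mathbf e\,dx\,dt'\lesssim\sup_{t'\le t}\|w(t')\|_{L^2}\|w(t')\|_{H^1}\lesssim e^{-8\nu|t|}.
\]
On the set in question the weight is at most $e^{7\nu|t|/2}$, and $\jx\lesssim_\kappa\langle t\rangle$. Summing over unit time intervals gives the result.
\end{proof}

\subsection{Exponential decay}

\begin{proposition}\label{some}
$\E_\kappa<\infty$ for some $\kappa>0$.
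\end{proposition}

\begin{proof}
\textbf{Step one: the weight.} Let $T$ be large and $M=\theta T$, where $0<\theta<1$ will be fixed below. For $t\ge-T$ put
\[
s=t+2T\ge T,\qquad X=4vs+T^\eps s^{1-\eps},\qquad z=r/X .
\]
Then $4vs\le X\le5vs$, $0<X'\le5v$, and
\begin{equation}\label{decel}
-X''=\eps(1-\eps)T^\eps s^{-1-\eps}.
\end{equation}
Fix a smooth $\eta$ with $0\le\eta\le1$, $\eta=0$ for $z\le1/4$, and $\eta=1$ for $z\ge1/2$. Define $Q$ by $Q(0)=Q'(0)=0$ and
\[
Q''=\eta^2q,\qquad q(z)=z^{-2-\eps}\exp\big(-M(1-z)_+^2\big).
\]
Let $S=zQ'-Q=\int_0^zyQ''(y)\,dy$. The functions $Q'$ and $S$ are bounded uniformly in $M$, and $Q'\le4S$, $Q\le zQ'$. We apply Lemma \ref{VL} with $b=XQ(z)$. Direct differentiation gives
\begin{gather*}
b_r=Q',\qquad b_t=-X'S,\qquad h^2=Q''/X,\qquad \vartheta=-X'z/2,\\
b_{tt}-4\vartheta^2h^2=-X''S,\qquad b_t-2\vartheta b_r=X'Q .
\end{gather*}
On the support of $b$, \eqref{short} gives $|\tilde F|\le V|W|$ with $V=C(zs)^{-1-\eps}$.

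\textbf{Step two: the region $z\ge3/4$.} On $[1/2,\infty)$ we have $|(\log q)'|\lesssim M$ and $(\log q)''\ge-2M$. Integrating over $[z-1/M,z]$ in the definition of $S$ gives the first of the bounds
\[
Q''\lesssim MS,\qquad Q'\lesssim z^{2+\eps}Q'' .
\]
The second holds because $\exp(-M(1-z)_+^2)$ is nondecreasing. Therefore
\[
\Gamma\ge-X''S-\frac{2MQ''}{X^3}-\frac{Q'}{r^3}\ge\big(-X''-CM^2s^{-3}\big)S .
\]
Note that $M^2s^{-3}\le\theta^2T^\eps s^{-1-\eps}$. Next, since $M\le X$,
\[
\zeta\lesssim X'Q+\frac{MQ'+Q''}{X}\lesssim zS .
\]
By \eqref{B},
\[
2|\tilde F||\tilde BW|\le2|\D W|^2+\Big(\frac{2V^2XQ'^2}{Q''}+2V\zeta\Big)|W|^2\le2|\D W|^2+Cs^{-1-\eps}S|W|^2 .
\]
The constants $C$ here do not depend on $\theta$ or $T$. Fix $\theta$ small, and then take $T$ large. By \eqref{decel}, the integrand of \eqref{VLeq} in this region is at least
\[
2|\D W|^2+cT^\eps s^{-1-\eps}S|W|^2 .
\]

\textbf{Step three: the region $1/4\le z\le3/4$.} Here $Q'$, $S$ and $sh^2$ are $O(e^{-M/16})$, and $|hh_{rr}|+h_r^2\lesssim M^2s^{-3}e^{-M/16}$. Since $-X''S\ge0$, the integrand of \eqref{VLeq} is at least
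\[
-Ce^{-M/16}\big(M^2s^{-3}+s^{-1-\eps}\big)\big(|W|^2+|W_r|^2\big).
\]
By the $H^1$ bound, the contribution of this region over all $s\ge T$ is at least $-Ce^{-M/16}$.

\textbf{Step four: conclusion.} The weight vanishes for $r\le vs$, so
\[
|m(t)|\lesssim\|w(t)\|_{L^2(r>vs)}\|w(t)\|_{H^1}.
\]
By \eqref{past}, $|m(-T)|\lesssim e^{-\gamma T}$. By \eqref{future}, $m(t_j)\to0$ along a sequence $t_j\to\infty$. Hence
\[
\iiint_{t\ge-T,\ z\ge3/4}|\D W|^2+T^\eps s^{-1-\eps}S|W|^2\lesssim e^{-\gamma T}+e^{-\theta T/16}.
\]
If $|t|\le T$ and $30vT\le r\le60vT$, then $2\le z\le15$. There $S\approx1$, $h^2\approx T^{-1}$ and $|\vartheta|+|h_r|/h\lesssim1$. Thus there is $c_1>0$ such that, for all large $T$,
\begin{equation}\label{shell}
\iint_{|t|\le T,\ 30vT\le r\le60vT}\mathbf e\,dx\,dt\lesssim e^{-c_1T}.
\end{equation}

Let $K\ge60v$. The part of $\{r\ge K|t|\}$ with $30vT\le r\le60vT$ lies in the domain of \eqref{shell}, and on it $2(\kappa r-\nu t)\le120v(\kappa+\nu/K)T$. Choose $K$ large and then $\kappa$ small, so that this is at most $c_1T/2$ and $\kappa K\le\frac34\nu$. Summing over dyadic $T$ shows that $\E_\kappa(\{r\ge K|t|\})<\infty$. Lemma \ref{margin} controls the complement.
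\end{proof}

\subsection{Decay faster than any exponential}

\begin{proposition}\label{all}
$\E_\kappa<\infty$ for every $\kappa>0$.
\end{proposition}

\begin{proof}
Suppose not, and let $\kappa\in(0,\infty)$ be the supremum of the $\kappa'$ with $\E_{\kappa'}<\infty$. Put $K=2\kappa/\nu$. For a compact set $\Omega\subset\{r>0\}$, let $L\Omega$ be its dilate. As $L\to\infty$,
\begin{equation}\label{two}
\E_\kappa(L\Omega)\le e^{o(L)},\qquad\text{and}\qquad
\E_\kappa(L\Omega)\lesssim e^{-cL}\ \text{ if }\Omega\subset\{t>Kr\}.
\end{equation}
The first bound follows from the definition of $\kappa$, and the second from Lemma \ref{margin}. We claim that
\begin{equation}\label{gain}
\E_\kappa(L\Omega_0)\lesssim e^{-cL},\qquad \Omega_0=\{|t|\le2K,\ 1\le r\le2\}.
\end{equation}
Given \eqref{gain}, a dyadic sum shows that $\E_{\kappa'}(\{|t|\le Kr\})<\infty$ for $\kappa'$ slightly larger than $\kappa$. If $\kappa'\le3\kappa/2$, Lemma \ref{margin} controls $\{|t|\ge Kr\}$. This contradicts the choice of $\kappa$, so it remains to prove \eqref{gain}.

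Let
\[
\mathcal R=\{-5K\le t\le4K,\ \tfrac12\le r\le\tfrac52\},\qquad \chi=t+4K-7K(r-\tfrac32)^2 .
\]
Then $\chi>0$ on $\Omega_0$. At every point of $\partial\mathcal R$, either $\chi<0$ or $t>Kr$. Indeed, $\chi<0$ on the side $t=-5K$, and $t>Kr$ on the side $t=4K$. On the other two sides $\chi=t-3K$. We can therefore choose a smooth $\rho$, supported in the interior of $\mathcal R$, which equals one near $\Omega_0\cup(\mathcal R\cap\{\chi\ge0,\ t\le Kr\})$. Then
\[
\operatorname{supp}\nabla\rho\subset\Omega_1\cup\Omega_2,\qquad \Omega_1\subset\mathcal R\cap\{\chi<0\},\quad\Omega_2\subset\mathcal R\cap\{t>Kr\},
\]
with $\Omega_1,\Omega_2$ compact.

The operator $\mathcal L=(\partial_t+\frac\nu\kappa\partial_r)^2+4\kappa^2\partial_r^2$ is elliptic, and $\nabla\chi\ne0$. Fix $k$ so large that $\Psi=e^{k\chi}-1$ satisfies $\mathcal L\Psi>0$ on $\mathcal R$. For small $\sigma>0$ define, on $L\mathcal R$,
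\[
\varphi=\kappa r-\nu t+\sigma L\Psi(t/L,r/L),\qquad b=e^{2\varphi}.
\]
Then $\varphi_r=\kappa+O(\sigma)$ and $\varphi_t=-\nu+O(\sigma)$. Derivatives of $\varphi$ of order $j\ge2$ are $O(\sigma L^{1-j})$. In particular, for large $L$, $h^2=(4\varphi_r^2+2\varphi_{rr})b\approx b$. Expanding $\Gamma=b_{tt}-b_{tr}^2/b_{rr}+h^2(\log h^2)_{rr}-r^{-3}b_r$, we find
\begin{align*}
\Gamma&=2b\Big(\varphi_{tt}-2\frac{\varphi_t}{\varphi_r}\varphi_{tr}+\Big(\frac{\varphi_t^2}{\varphi_r^2}+4\varphi_r^2\Big)\varphi_{rr}+O(L^{-2})\Big)\\
&=2b\Big(\frac\sigma L\big((\mathcal L\Psi)(t/L,r/L)+O(\sigma)\big)+O(L^{-2})\Big).
\end{align*}
So for fixed small $\sigma$ and large $L$ we have $\Gamma\ge c_\sigma b/L$. Also
\[
|\tilde BW|\lesssim\sqrt b\,|\D W|+b|W|,\qquad b|W_r|^2\lesssim|\D W|^2+b|W|^2 .
\]

Apply Lemma \ref{VL} to $\rho(t/L,r/L)w$, with $W$ and $\tilde F$ now referring to this function. There are no boundary terms, so the Cauchy--Schwarz inequality gives
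\[
\iiint|\D W|^2+L^{-1}b|W|^2\lesssim_\sigma L\iiint b|\tilde F|^2 .
\]
By \eqref{short},
\[
|\tilde F|\lesssim L^{-1-\eps}|W|+r^{(n-1)/2}\,\mathbf e^{1/2}\,1_{L(\Omega_1\cup\Omega_2)}.
\]
The first term is absorbed by the left side when $L$ is large. Since $\Psi>0$ on $\Omega_0$, $\Psi\le-c$ on $\Omega_1$ and $\Psi\le C$ on $\Omega_2$, we obtain
\[
\E_\kappa(L\Omega_0)\lesssim_\sigma L^2\big(e^{-2c\sigma L}\E_\kappa(L\Omega_1)+e^{2C\sigma L}\E_\kappa(L\Omega_2)\big).
\]
For $\sigma$ small enough, \eqref{two} now yields \eqref{gain}.
\end{proof}

\subsection{Proof of Theorem \ref{lin} and an example}

\begin{proof}[Proof of Theorem \ref{lin}]
Let $\varphi=\kappa g(x_1)-\nu t$, where $g(0)=0$ and $g'=2+\arctan x_1$. Then
\[
e^\varphi(i\partial_t-H_0)e^{-\varphi}=\big(i\partial_t+\Delta+\kappa^2g'^2\big)+\big(-2\kappa g'\partial_1-\kappa g''+i\nu\big).
\]
The first bracket is symmetric and the second is antisymmetric. Their commutator is
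\[
-4\kappa\,\partial_1g''\partial_1+4\kappa^3g'^2g''-\kappa g''''.
\]
We have $g'>2/5$, $g''=\langle x_1\rangle^{-2}$ and $|g''''|\lesssim g''$. Hence, for large $\kappa$ and $f\in C_c^\infty(\R^{n+1})$,
\begin{equation}\label{carl}
\kappa^3\iint e^{2\varphi}\frac{|f|^2}{\langle x_1\rangle^2}\lesssim\iint e^{2\varphi}|(i\partial_t-H_0)f|^2 .
\end{equation}
By mollification, \eqref{carl} also holds for $f=\rho(t/R)\rho(r/R)w$, where $\rho\in C_c^\infty(\R)$ equals one on $[-1,1]$. Fix $\kappa$ so large that the term coming from \eqref{short} is absorbed by the left side. Since $|g|\le4r$, the terms with derivatives of $\rho$ are bounded by $C\E_{4\kappa}(\{\max(|t|,r)\ge R\})$. By Proposition \ref{all} this tends to zero as $R\to\infty$. Thus $w=0$.
\end{proof}

\begin{example}[The case $\eps=0$]\label{sharp}
For $t\le0$ let $w=e^{2t-(1-i)\jx}$. Then $(i\partial_t-H_0)w=O(\jx^{-1})w$. For $t\ge0$ continue $w$ by the contraction semigroup $\partial_tw=i\Delta w-\jx^{-1}w$. The solution stays bounded in $H^2$, so $\|\jx w(t)\|_{L^2}\lesssim1+t$. By H\"older's inequality,
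\[
\frac d{dt}\|w\|_{L^2}^2=-2\int\jx^{-1}|w|^2\le-\frac{2\|w\|_{L^2}^3}{\|\jx w\|_{L^2}}\le-\frac{c\|w\|_{L^2}^3}{1+t}.
\]
Thus $\|w(t)\|_{L^2}\to0$ as $t\to+\infty$. All hypotheses of Theorem \ref{lin} hold with $\eps=0$, but $w\ne0$.
\end{example}

\section{Application to NLS equations}\label{s4}

\subsection{Pointwise decay of localized solutions}

Condition \eqref{loc} contains no rate of decay. The next lemma provides one. Its proof uses the splitting into incoming and outgoing waves, as in the radial estimates of \cite{T04}. Let $P_N$, $N\in2^{\mathbb Z}$, be the Littlewood--Paley projections.

\begin{lemma}\label{decay}
A localized solution satisfies
\[
|\psi(x,t)|\lesssim\jx^{-3/4},\qquad \|P_N\psi(t)\|_{L^\infty}\lesssim N^{5/8}\langle N\rangle^{-1},
\]
uniformly in $t$. The constants are uniform over any family for which \eqref{loc} holds uniformly.
\end{lemma}

\begin{proof}
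Write $F=\N(x,t,\psi)$. By \eqref{N},
\[
|F|+|\nabla F|\lesssim(\jx^{-3}+|\psi|^2)(|\psi|+|\nabla\psi|).
\]
So $F$ is bounded in $L^1\cap W^{1,8/7}$. Let $a(R)=\sup_{t,\,|x|\ge R}|\psi|$. Since $\frac78=\frac38+\frac12$ and $\int_{|x|\ge R}|\psi|^{16/3}\lesssim a(R)^{10/3}$, H\"older's inequality gives
\begin{equation}\label{tail}
\|F(t)\|_{W^{1,8/7}(|x|>R)}\lesssim R^{-15/8}+a(R)^{5/4},\qquad R\ge1 .
\end{equation}

Let $p$ be a real smooth symbol supported in $\frac12\le|\xi|\le2$, and let $x_0\in\R^3$. Set
\[
g_\sigma(y)=(2\pi)^{-3}\int e^{i(y-x_0)\cdot\xi-i\sigma|\xi|^2}p(\xi/N)\,d\xi .
\]
By \eqref{loc} and dispersion, $\int\psi(t+\sigma)\bar g_\sigma\,dy\to0$ as $\sigma\to\pm\infty$. Duhamel's formula therefore gives, for \emph{either} choice of sign,
\begin{equation}\label{duh}
|p(-i\nabla/N)\psi(x_0,t)|\le\int_{\pm\sigma>0}\Big|\int F(y,t+\sigma)\bar g_\sigma(y)\,dy\Big|\,d\sigma .
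\end{equation}
The dispersive estimate gives $\|g_\sigma\|_{L^8}\lesssim N^{21/8}\langle N^2\sigma\rangle^{-9/8}$. For $N\ge1$ we can also write $g_\sigma$ as $N^{-1}$ times the divergence of a function of the same type. Thus, for any $G$,
\begin{equation}\label{far}
\int_\R\Big|\int G(y,\sigma)\bar g_\sigma(y)\,dy\Big|\,d\sigma\lesssim N^{5/8}\langle N\rangle^{-1}\sup_\sigma\|G(\sigma)\|_{W^{1,8/7}} .
\end{equation}
This proves the bound for $P_N\psi$. It is summable in $N$, so $\psi(t)$ is uniformly continuous in $x$, uniformly in $t$. Together with \eqref{loc}, this shows that $a(R)\to0$.

Now let $x_0=R\omega$ with $R\ge20$. By Bernstein's inequality, the frequencies below $R^{-1/2}$ contribute $O(R^{-3/4})$ to $\psi(x_0,t)$. For each $N\gtrsim R^{-1/2}$, split the symbol of $P_N$ smoothly into two pieces, supported in $\{\pm\xi\cdot\omega\ge-|\xi|/4\}$, and use \eqref{duh} with the corresponding sign. Write $F=\chi F+(1-\chi)F$, where $\chi$ is a smooth cutoff at scale $R$, equal to one for $|y|\le R/20$ and to zero for $|y|\ge R/10$.

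With these choices of sign,
\[
|R\omega+2\sigma\xi|^2\ge R^2+4\sigma^2|\xi|^2-R|\sigma||\xi|\ge\tfrac34(R^2+4\sigma^2|\xi|^2).
\]
On the support of $\chi$, the gradient $y-R\omega-2\sigma\xi$ of the phase therefore has size at least $c(R+N|\sigma|)$. Integration by parts gives $|g_\sigma(y)|\lesssim N^3(NR+N^2|\sigma|)^{-4}$ there. So $\chi F$ contributes $O(N^{-2}R^{-3})$, and the sum over $N$ is $O(R^{-2})$. For $(1-\chi)F$ we use \eqref{far} and \eqref{tail}. Altogether,
\[
a(R)\le C\big(R^{-3/4}+a(R/20)^{5/4}\big).
\]
For large $R$ we have $Ca(R/20)^{1/4}\le\frac12\,20^{-3/4}$. Iterating, we conclude that $R^{3/4}a(R)$ is bounded.
\end{proof}

\begin{remark}\label{cubic}
Suppose that the first two bounds in \eqref{N} hold for all $z$ with one constant, as they do for the cubic equation. Then Sobolev's inequality alone bounds $F$ in $W^{1,8/7}$. In this case \eqref{duh} and \eqref{far} show that the $L^\infty$ bound in \eqref{loc} follows from the other conditions.
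\end{remark}

\subsection{Proof of Theorem \ref{pairs}}

\begin{proof}
Let $w=\tilde\psi-\psi$. By \eqref{N} and Lemma \ref{decay},
\[
|(i\partial_t-H_0)w|\lesssim(\jx^{-3}+|\psi|^2+|\tilde\psi|^2)|w|\lesssim\jx^{-3/2}|w| .
\]
This inequality is preserved when $w(x,t)$ is replaced by $\bar w(x,-t)$, so we may assume \eqref{past}. Condition \eqref{future} follows from \eqref{loc}. By Theorem \ref{lin}, $w=0$.
\end{proof}

\section{Entropy of compact invariant sets}\label{s5}

In this section $\K$ is a compact invariant set. We regard $L^2$ as a real Hilbert space, with norm $\|\cdot\|$. By Gronwall's inequality, the solution $\psi_u$ with data $u\in\K$ is unique and depends Lipschitz continuously on $u$ for bounded times. All values $\psi_u(t)$ thus lie in one compact set, the image of $\K\times[0,1]$. Hence these solutions are localized, and Lemma \ref{decay} applies uniformly.

\subsection{Some lemmas}

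Let $A(u)$ be the map $\xi(0)\mapsto\xi(1)$ for the linearized equation
\[
i\partial_t\xi=H_0\xi+D_z\N(x,t,\psi_u)\xi .
\]
Fix $C_0\ge1$ such that $e^{C_0}$ bounds $\|A(u)^{\pm1}\|$ and the Lipschitz constants of $\U^{\pm1}$. We write $A^k(u)$, $k\in\mathbb Z$, for the products of these operators along the orbit of $u$.

\begin{lemma}\label{linz}
$A(u)$ is norm continuous in $u\in\K$, and $A(u)-e^{-iH_0}$ is compact. Moreover,
\[
\|\U\tilde u-\U u-A(u)(\tilde u-u)\|\le C_1\|\tilde u-u\|^2,\qquad u,\tilde u\in\K .
\]
\end{lemma}

\begin{proof}
Let $w=\psi_{\tilde u}-\psi_u$ on $[0,1]$. By Lemma \ref{decay}, $\|w\|_{L^\infty}\lesssim N^{3/2}\|\tilde u-u\|+N^{-3/8}$ for all $N\ge1$. So $D_z\N(x,t,\psi_u)$ depends continuously on $u$ in $L^\infty$, and $A$ is continuous.

By Kato's local smoothing estimate, bounded data give solutions $\xi$ which are bounded in $L^2([0,1];H^{1/2}_{\rm loc})$, with $\partial_t\xi$ bounded in $H^{-2}$. So $\xi(0)\mapsto\xi$ is compact into $L^2([0,1]\times\{|x|<R\})$ for each $R$. Since $|D_z\N|\lesssim\jx^{-3/2}$, the Duhamel term $A(u)-e^{-iH_0}$ is compact.

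Finally, $w$ solves the linearized equation with an error $O(|w|^2)$. By Strichartz estimates, its norm in $L^1_tL^2_x$ is at most $C\|w\|_{L^{8/3}_tL^4_x}^2\lesssim\|w(0)\|^2$.
\end{proof}

The next lemma is the only place in this section where Theorem \ref{pairs} is used.

\begin{lemma}\label{nopairs}
Given $\lambda,C,\rho>0$, there is an integer $L\ge1$ with the following property. If $u,\tilde u\in\K$ and $\|\U^{-j}\tilde u-\U^{-j}u\|\le Ce^{-\lambda j}$ for $1\le j\le L$, then $\|\tilde u-u\|\le\rho$.
\end{lemma}

\begin{proof}
Otherwise compactness gives $u,\tilde u\in\K$ with $\|\tilde u-u\|\ge\rho$ which satisfy the inequality for all $j\ge1$. By Gronwall's inequality, the two solutions approach each other exponentially as $t\to-\infty$. This contradicts Theorem \ref{pairs}.
\end{proof}

\begin{lemma}\label{cone}
Let $\mu$ be an ergodic invariant probability measure on $\K$. There are arbitrarily small $\lambda>0$ for which the following holds. There exist $c_0>0$ and, on an invariant set of full measure, measurable families of finite rank projections $\Pi(u)$, norms $|\cdot|_u$ and numbers $\Lambda(u)\ge1$, with
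\begin{equation}\label{norms}
\tfrac12\|\xi\|\le|\xi|_u\le\Lambda(u)\|\xi\|,\qquad\Lambda(\U u)\le e^{2C_0}\Lambda(u).
\end{equation}
Call $\xi$ \emph{unstable at $u$} if $|\xi|_u=|\Pi(u)\xi|_u$. Let $\tilde u\in\K$, $w=\tilde u-u$ and $w'=\U\tilde u-\U u$, and assume $\Lambda(u)\|w\|\le c_0$. Then:
\begin{enumerate}
\item If $w$ is unstable at $u$, then $w'$ is unstable at $\U u$ and $|w'|_{\U u}\ge e^\lambda|w|_u$.
\item If $w'$ is not unstable at $\U u$, then $|w'|_{\U u}\le e^\lambda|w|_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{linz}, each $A^k(u)$ is a unitary operator plus a compact one. The exponential growth rate of its measure of noncompactness is therefore at most zero. For such a cocycle, the multiplicative ergodic theorem of Lian and Lu \cite{LL} (see also \cite{GQ}) states the following. The positive Lyapunov exponents have finite multiplicity and can accumulate only at zero. If $0<\lambda_-<\lambda_+$ and $[\lambda_-,\lambda_+]$ contains no exponent, then almost everywhere there is a measurable invariant splitting $L^2=E(u)\oplus E'(u)$ into closed subspaces, with $\dim E<\infty$, such that
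\[
\limsup_{k\to\infty}\frac1k\log\|A^{-k}\xi\|<-\lambda_+\ \ (\xi\in E),\qquad
\limsup_{k\to\infty}\frac1k\log\|A^k\xi\|<\lambda_-\ \ (\xi\in E').
\]
The case $E=\{0\}$ is allowed. Choose such an interval with $\lambda_+<1$ as small as we like.

Let $\Pi$ be the projection onto $E$ along $E'$, and let $\Pi'=1-\Pi$. Define
\[
|\xi|_u=\max\Big\{\sup_{k\ge0}e^{\lambda_+k}\|A^{-k}\Pi\xi\|,\ \sup_{k\ge0}e^{-\lambda_-k}\|A^k\Pi'\xi\|\Big\}.
\]
Clearly $\|\xi\|\le2|\xi|_u$. By the uniform boundedness principle, $\Lambda(u)=\sup_{\|\xi\|=1}|\xi|_u$ is finite. The definition gives
\[
e^{\lambda_+}|\Pi\xi|_u\le|A\Pi\xi|_{\U u}\le e^{C_0}|\Pi\xi|_u,\qquad |A\Pi'\xi|_{\U u}\le e^{\lambda_-}|\Pi'\xi|_u .
\]
In particular $|A\xi|_{\U u}\le e^{C_0}|\xi|_u$. Together with $\|A^{-1}\|\le e^{C_0}$, this proves \eqref{norms}.

Define $\lambda$ by $e^\lambda=\frac12(e^{\lambda_-}+e^{\lambda_+})$. By Lemma \ref{linz} and \eqref{norms}, if $c_0$ is small then
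\[
|w'-Aw|_{\U u}\le2C_1e^{2C_0}c_0|w|_u\le\tfrac12(e^{\lambda_+}-e^{\lambda_-})|w|_u .
\]
Hence $|\Pi'w'|_{\U u}\le e^\lambda|w|_u$ in all cases, and $|\Pi w'|_{\U u}\ge e^\lambda|w|_u$ when $w$ is unstable. Both assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We use the lower bound in the Brin--Katok theorem \cite{BK}, which holds for finite or infinite entropy; see \cite[Theorem 2.9]{Ri}. Let
\[
B_N(u,\delta)=\{\tilde u\in\K:\|\U^k\tilde u-\U^ku\|\le\delta\text{ for }0\le k<N\}.
\]
If $\mu$ is ergodic, then for almost every $u$,
\begin{equation}\label{BK}
\lim_{\delta\downarrow0}\liminf_{N\to\infty}-\frac1N\log\mu(B_N(u,\delta))\ge h_\mu(\U).
\end{equation}

\begin{proof}
Let $\mu$ be ergodic, let $0<h_0<h_\mu(\U)$, and let $Z$ be a Borel set with $\mu(Z)>0$. Take $\lambda$ as in Lemma \ref{cone}. We shall prove that
\begin{equation}\label{dim}
\dim_HZ\ge\frac{h_0}{6\lambda}.
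\end{equation}
Since $\lambda$ is arbitrarily small, this proves part 1. Part 2 then follows from the variational principle, which says that the topological entropy is the supremum of $h_\mu(\U)$ over ergodic $\mu$.

\textbf{Step one: a good set.} The finite rank operators are separable in norm. So there are a set $G\subset Z$ of positive measure, a number $\Lambda_0$ and a finite rank operator $\Pi_0$ such that $\Lambda\le\Lambda_0$ and $\|\Pi-\Pi_0\|\le1/(4\Lambda_0)$ on $G$. If $\xi$ is unstable at $u\in G$, then $\|\xi\|\le2|\Pi(u)\xi|_u\le2\Lambda_0\|\Pi(u)\xi\|$. Hence
\begin{equation}\label{graph}
\|\xi\|\le4\Lambda_0\|\Pi_0\xi\| .
\end{equation}
By \eqref{BK}, we can fix $0<\delta<c_0/\Lambda_0$ and a set $G'\subset G$ of positive measure such that
\begin{equation}\label{small}
\mu(B_N(u,\delta))\le e^{-h_0N}\qquad\text{for all }u\in G',\ N\ge N_0 .
\end{equation}

Let $\tau(u)$ be the first return time of $u\in G$ to $G$, and put $\rho_m=\delta e^{-3C_0m}$. Suppose that $u\in G$, $\tau(u)=m$ and $\|\tilde u-u\|\le\rho_m$. By \eqref{norms} and the Lipschitz bound,
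\begin{equation}\label{exc}
\|\U^j\tilde u-\U^ju\|\le\delta,\qquad\Lambda(\U^ju)\|\U^j\tilde u-\U^ju\|\le c_0\qquad(0\le j<m).
\end{equation}
For each $m\ge1$, partition the bounded finite-dimensional set $\Pi_0\K$ into at most $e^{C_2m}$ cells of diameter at most $\rho_m/(4\Lambda_0)$. The constant $C_2$ does not depend on $m$.

\textbf{Step two: coding the long excursions.} Let $\beta>0$ be small, with $3C_0\beta\le\lambda$. By Kac's lemma $\tau$ is integrable on $G$. Fix $m_0$ so that
\[
f=\tau\,1_{G\cap\{\tau>m_0\}}\qquad\text{satisfies}\qquad\int f\,d\mu<\beta .
\]
By Birkhoff's theorem, there are a set $G''\subset G'$ of positive measure and a number $N_1$ such that
\begin{equation}\label{birk}
\sum_{0\le k<N}f(\U^ku)\le\beta N\qquad\text{for all }u\in G'',\ N\ge N_1 .
\end{equation}
The \emph{$N$-code} of $u\in G''$ lists the times $k<N$ with $f(\U^ku)>0$. For each of these it records $m=\tau(\U^ku)$, and the cell of the $m$-th partition that contains $\Pi_0\U^ku$.

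The intervals $[k,k+m)$ are disjoint subsets of $[0,2N)$, of total length at most $\beta N$. They are determined by their sets of first and last points. The number of codes is therefore at most
\[
\Big(\sum_{j\le\beta N}\binom{2N}{j}\Big)^2e^{C_2\beta N}.
\]
We choose $\beta$ so that this is at most $e^{h_0N/2}$. This is possible because $C_2$ was fixed before $\beta$ and $m_0$. Finally, let $L$ be given by Lemma \ref{nopairs} with $C=2c_0e^\lambda$ and $\rho=\rho_{m_0}$.

\textbf{Step three: nearby points with the same code stay close.} Let $N$ be large. Suppose that $u,\tilde u\in G''$ have the same $N$-code and $\|\tilde u-u\|\le e^{-3\lambda N}$. Write $u_k=\U^ku$, $w_k=\U^k\tilde u-\U^ku$ and $|w_k|=|w_k|_{u_k}$. We claim that
\begin{equation}\label{claim}
\|w_k\|\le\rho_{\tau(u_k)}\qquad\text{whenever }0\le k<N\text{ and }u_k\in G .
\end{equation}
We argue by induction on these times $k$. By the induction hypothesis and \eqref{exc}, Lemma \ref{cone} applies at every time $j<k$. Put $m=\tau(u_k)$. By \eqref{birk}, $m\le\max(m_0,\beta N)$. For large $N$ this gives $\rho_m\ge\delta e^{-\lambda N}$.

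Suppose first that $k<L$, or that $w_{k-L}$ is not unstable. In the second case none of $w_0,\dots,w_{k-L}$ is unstable, so $|w_{k-L}|\le e^{\lambda N}|w_0|$. In both cases, for large $N$,
\[
\|w_k\|\le2\Lambda_0e^{C_0L}e^{\lambda N}\|w_0\|\le\delta e^{-\lambda N}\le\rho_m .
\]

Suppose now that $k\ge L$ and $w_{k-L}$ is unstable. Then $w_{k-L},\dots,w_k$ are all unstable. If $m>m_0$, then $\Pi_0\U^ku$ and $\Pi_0\U^k\tilde u$ lie in the same cell, and \eqref{graph} gives $\|w_k\|\le\rho_m$. If $m\le m_0$, we use $|w_{k-1}|\le c_0$ to get
\[
\|w_{k-j}\|\le2|w_{k-j}|\le2e^{-\lambda(j-1)}|w_{k-1}|\le2c_0e^\lambda e^{-\lambda j},\qquad1\le j\le L .
\]
Lemma \ref{nopairs} then gives $\|w_k\|\le\rho_{m_0}\le\rho_m$. This proves \eqref{claim}. By \eqref{exc}, $\tilde u\in B_N(u,\delta)$.

\textbf{Step four: conclusion.} Let $Y$ be a closed set of diameter at most $e^{-3\lambda N}$, with $N$ large. By Steps two and three, $G''\cap Y$ is covered by at most $e^{h_0N/2}$ sets $B_N(u,\delta)$ with $u\in G''$. By \eqref{small}, $\mu(G''\cap Y)\le e^{-h_0N/2}$. Hence
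\[
\mu(G''\cap Y)\lesssim(\operatorname{diam}Y)^{h_0/(6\lambda)}
\]
for all closed sets $Y$ of sufficiently small diameter. Since $G''\subset Z$ and $\mu(G'')>0$, the mass distribution principle gives \eqref{dim}.
\end{proof}

\end{document}
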